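\documentclass[runningheads]{llncs}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{cite}

\begin{document}

\title{Density and Thickness of Simple $k$-Quasi-Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A drawing of a graph is $k$-quasi-planar if no $k$ edges cross
pairwise. It is conjectured that such drawings have $O(n)$ edges for
every fixed $k$. For $k\geq 5$, the best upper bound has been
$O(n\log n)$, for straight-line drawings since 1997 and for simple
drawings since 2015. We prove that simple $k$-quasi-planar drawings,
and straight-line ones in particular, have
$O(n(\log\log n)^{2k-8})$ edges. The same bound holds for drawings
with $x$-monotone edges, which need not be simple. Consequently, the
underlying graphs have thickness $O((\log\log n)^{2k-8})$.
\end{abstract}

\section{Introduction}

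How many edges force a given pattern of crossings is one of the basic
questions on drawings of graphs. A drawing is \emph{$k$-quasi-planar}
if it has no $k$ pairwise crossing edges, so that the
$2$-quasi-planar drawings are the planar ones. It is \emph{simple} if
any two edges have at most one point in common. Every straight-line
drawing is simple.

The \emph{thickness} of a graph is the least number of planar graphs
that cover its edges. Its \emph{geometric thickness} is the least
number of colors for the edges of a straight-line drawing such that
crossing edges have different colors. A drawing with $t$ such colors
is $(t+1)$-quasi-planar. Brandenburg \cite{b-21} proved that two
colors suffice for 1-planar graphs, and asked for the geometric and
the general thickness of further classes, among them the $k$-planar
and the quasi-planar graphs. For $k$-planar graphs both parameters
are bounded, as noted by F\"orster et al.~\cite{f-23}. For
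$k$-quasi-planar graphs the question is much harder. The class is
closed under taking subgraphs, so its thickness is bounded if and
only if its graphs have $O(n)$ edges. That they do is a well-known
conjecture, see Pach, Shahrokhi and Szegedy \cite{pss-96} and
\cite[Sect.~9.6]{bmp-05}.

The conjecture holds for $k=3$ \cite{aapps-97,at-07}, for $k=4$
\cite{a-09}, and for straight-line drawings with the vertices in
convex position \cite{cp-92}. It is open for every $k\geq 5$, even
for straight-line drawings. Pach et al.~\cite{pss-96} gave the bound
$O(n\log^{2k-4}n)$ for simple drawings. In 1997, Valtr
\cite{v-97,v-98} obtained $O(n\log n)$ for straight-line drawings and
for simple drawings with $x$-monotone edges. Later work extended this
bound to larger classes: Fox, Pach and Suk \cite{fps-13} to all
drawings with $x$-monotone edges, Suk and Walczak \cite{sw-15} to all
simple drawings, and Rok and Walczak \cite{rw-19b} to drawings in
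which two edges cross a bounded number of times. For arbitrary
drawings the bound is $n(\log n)^{O(\log k)}$ \cite{fp-12,fps-24}. To
our knowledge, no bound below $n\log n$ was known for any $k\geq5$,
even for straight-line drawings. The conjecture cannot be proved by
coloring the edges with few colors, since there are families of
segments with no three pairwise crossing and with arbitrarily large
chromatic number \cite{pkk-14}.

We show that simple $k$-quasi-planar drawings have
\[
O\bigl(n(\log\log n)^{2k-8}\bigr)
\]
edges for every fixed $k\geq 4$. This does not settle the conjecture,
but it replaces the factor $\log n$ by a power of $\log\log n$.

Several ingredients are borrowed. We decompose the plane along root
paths of a spanning tree, as Lipton and Tarjan \cite{lt-79} and
Thorup \cite{t-04} do for planar graphs, and we obtain the tree from
the coloring theorem for outerstring graphs \cite{rw-19a}. Treating a
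group of vertices as a single vertex is in the spirit of Marcus and
Tardos \cite{mt-04}. A second bisection, applied to the levels of a
first one, resembles the $O(\log\log n)$ coloring of rectangle
overlap graphs by Krawczyk, Pawlik and Walczak \cite{kpw-15}. The new
step is to classify the vertices of a region by the edges that pass
through it, and to charge each vertex according to the time at which
its class becomes small.

Section~\ref{sect:prelim} fixes the notation and states the results
that we use. In Section~\ref{sect:main}, we construct the
decomposition, count the edges between classes, and derive the
bounds. Open problems are listed in Section~\ref{sect:concl}.

\section{Preliminaries}\label{sect:prelim}

Graphs have no loops or multiple edges, and we identify a graph with
its drawing. Edges are simple polygonal arcs that do not pass through
vertices. Two edges have finitely many common points, each of which
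is a common end or a proper crossing. After a small perturbation,
which does not change the set of crossing pairs, no three edges cross
in one point. We add a point at infinity to the plane, so that every
face of a connected plane graph is an open disk. If such a face is
\emph{cut open}, it becomes a closed disk whose boundary is the
boundary walk of the face.

For a set $F$ of edges, $V(F)$ is the set of their ends. Let $g_k(n)$
be the maximum of $|E|/|V|$ over all simple $k$-quasi-planar drawings
with at most $n$ vertices. Logarithms are binary, $n$ is large, and
\emph{the constants in the $O$-notation depend only on $k$}.

We use the following three results.

\begin{proposition}[Ackerman \cite{a-09}]\label{prop:ack}
A $4$-quasi-planar drawing with $n\geq3$ vertices, simple or not, has
at most $36(n-2)$ edges.
\end{proposition}

\begin{proposition}[Rok and Walczak \cite{rw-19a}]\label{prop:rw}
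For every $k$ there is a number $\xi$ with the following property.
Consider finitely many curves in a closed disk, each with one end on
the boundary and otherwise in the interior. If no $k$ of them
intersect pairwise, then they can be colored with $\xi$ colors so
that curves of the same color are disjoint.
\end{proposition}

\begin{proposition}[Hanani \cite{h-34}, Tutte \cite{t-70}]\label{prop:ht}
If the edges of $K_{3,3}$ are drawn as arbitrary curves in general
position, then two edges without a common end cross an odd number of
times.
\end{proposition}

We also use Dilworth's theorem, by which a partial order without an
antichain of size $k$ is the union of $k-1$ chains, and the product
Ramsey theorem \cite{grs-90}. The latter gives a number $D=D(k)\geq2$
such that for every coloring of $\binom{[D]}{2}\times\binom{[D]}{2}$
with four colors there are $k$-sets $X,Y\subseteq[D]$ for which
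$\binom{X}{2}\times\binom{Y}{2}$ is monochromatic. The numbers $\xi$
and $D$ are fixed from now on.

Finally, we need the counting argument of K\H{o}v\'ari, S\'os and
Tur\'an \cite{kst-54}. Suppose that every $v$ in a set $W$ selects
$t(v)$ out of $M$ objects, and that no $D$ objects are all selected
by $D$ common members of $W$. Since $t\leq D-1+\binom{t}{D}$, we have
\begin{equation}\label{eq:kst}
\sum_{v\in W}t(v)\;\leq\; D\,|W|+D\,M^D .
\end{equation}

\section{The Number of Edges in Simple $k$-Quasi-Planar Drawings}
\label{sect:main}

The proof is by induction on $k$, since the edges that cross a fixed
edge form a $(k-1)$-quasi-planar drawing. A recursive bisection of
the drawing charges every vertex once per round, which costs a factor
$\log n$. We show that a constant fraction of all rounds can be paid
for with a factor $\log\log n$. In each region of the bisection, the
edges that pass through the region divide its vertices into classes.
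There are few edges between the classes of one region, by induction.
Seen from outside, a class behaves like a single vertex, so that a
typical vertex has neighbors in the large classes of only a few
regions. What remains are the edges inside small classes, and these
are counted recursively.

Let $k\geq5$, let $G$ be a simple $k$-quasi-planar drawing with $n$
vertices, and put $g=\max\{1,g_{k-1}(n)\}$. Thus every
$(k-1)$-quasi-planar set $F$ of edges of $G$ satisfies
$|F|\leq g|V(F)|$. We assume that the union of the edges is a
connected point set, since its components have no vertex in common
and can be treated one by one.

Two edges \emph{meet} if they cross or have a common end. Let $E_0$
consist of one edge, and let $E_{i}$ consist of the edges that meet
an edge of $E_{i-1}$ and are not in an earlier set. Let $G_i$ be the
graph formed by $E_i$ and $V(E_i)$. Edges that meet are in the same
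set or in consecutive sets. In particular, every vertex belongs to at
most two of the graphs $G_i$.

Fix $i\geq2$. The \emph{ground} is the union of the edges in
$E_0,\ldots,E_{i-2}$. It is connected and disjoint from $G_i$. Let
$P$ be the planarization of $E_0\cup\dots\cup E_i$. Its \emph{nodes}
are the ends and the crossings of these edges, and its
\emph{segments} are the arcs between consecutive nodes. It is a
connected plane graph without loops or multiple edges.

\begin{lemma}\label{lem:tree}
The graph $P$ has a spanning tree $T$, rooted in the ground, in which
the path from any node to the root consists of at most $2\xi$ arcs of
edges of $G$, followed by a path in the ground.
\end{lemma}

\begin{proof}
Let $U_0$ be the ground and let $U_1$ be the union of $U_0$ and the
edges of $E_{i-1}$. Cut the edges of $E_{i-1}$ at their common points
with $U_0$. Each resulting \emph{piece} runs in a face of $U_0$ and
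has an end on $U_0$, which we call its start. Cut the face open, move
coinciding starts slightly apart, and shorten each piece slightly at
its other end. Now two pieces intersect only if they belong to
distinct edges that cross. By Proposition~\ref{prop:rw}, the pieces
can be given \emph{ranks} $1,\ldots,\xi$ so that pieces of equal rank
do not cross. In the same way, cut the edges of $E_i$ at their common
points with $U_1$, and give these pieces ranks $\xi+1,\ldots,2\xi$.

Begin with a rooted spanning tree of the part of $P$ in the ground,
whose nodes have rank $0$. Process the pieces in the order of their
ranks. The start of a piece is already in the tree and has a smaller
rank. Walk along the piece from its start, and add every segment that
leads to a node not yet in the tree. This node gets the rank of the
piece. An interior node of a piece is on no other piece of the same
rank. Hence, the tree path from a node of rank $r\geq1$ runs back
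along one piece until it reaches a node of smaller rank. \qed
\end{proof}

We call the paths of Lemma~\ref{lem:tree} \emph{root paths}. They
allow us to bisect any subgraph of $G_i$ repeatedly, while every
region is bounded by few edges.

\begin{lemma}\label{lem:regions}
Let $H$ be a subgraph of $G_i$ with $m$ vertices, and let $L\geq1$.
There are connected plane graphs
$\Gamma_0\subseteq\Gamma_1\subseteq\dots\subseteq\Gamma_L$ and a set
$Z$ of $O(16^L)$ vertices of $G$ such that the following holds for
$H'=H-Z$.
\begin{enumerate}[(i)]
\item $\Gamma_0$ is a single point, and every face of $\Gamma_{j-1}$
contains at most $16$ faces of $\Gamma_j$.
\item No vertex of $H'$ lies on $\Gamma_L$, and every face of
$\Gamma_L$ contains at most $\max\{3,m/2^L\}$ vertices of $H'$.
\item The boundary walk of every face of every $\Gamma_j$ can be cut
into $O(1)$ \emph{sides}. Each side is disjoint from the edges of
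$H'$, or it is an arc of an edge of $G$ with both ends in $Z$, called
its \emph{guide}.
\end{enumerate}
\end{lemma}

\begin{proof}
Triangulate $P$ by adding arcs inside its faces. A \emph{link} is an
edge of the triangulation that is not in $T$. The links are dual to
the edges of a tree $\tau$ on the triangles, which has maximum degree
at most three. Assign each vertex of $H$ to an incident triangle, and
let the \emph{weight} of a set of triangles be the number of vertices
assigned to it. A single triangle has weight at most three.

A \emph{cluster} is a subtree of $\tau$ that is joined to the rest of
$\tau$ by at most three edges, its \emph{exits}. A cluster is split
as follows. First choose a triangle whose removal leaves at most
three subtrees, each with at most half of the weight. This triangle
becomes a cluster, and each subtree has at most four exits. If a
subtree has four, choose a triangle in it whose removal leaves
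subtrees with at most two of these four exits each. That triangle and
these subtrees are clusters. Altogether we obtain at most $16$
clusters, each of which is a single triangle or has at most half of
the weight. Starting from $\tau$, we split all clusters in $L$
rounds.

Call a link \emph{chosen} at depth $j$ if it lies between two
different clusters after round $j$. Let $\Gamma_j$ consist of the
root, the links chosen at depth $j$, and the root paths of their
ends. If $x$ links are chosen, then $\Gamma_j$ is a tree with $x$
additional edges and has $x+1$ faces. There are $x+1$ clusters, and
the triangles of each lie in one face. So the faces correspond
bijectively to the clusters, which gives (i).

Fewer than $16^L$ links are chosen at depth $L$. For each end $p$ of
such a link, put into $Z$ the ends of the at most $2\xi$ edges that
cover its root path outside the ground. If $p$ is a vertex, put it
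into $Z$, too. If $p$ is a crossing, put the ends of both edges
through $p$ into $Z$. Then $|Z|=O(16^L)$. No vertex of $H'$ lies on
$\Gamma_L$, and the chosen links and the ground are disjoint from the
edges of $H'$. A vertex of $H'$ lies in the same face of $\Gamma_L$
as the triangle to which it is assigned. This gives (ii).

The boundary walk of a face of $\Gamma_j$ passes once through each of
the at most three links that are dual to the exits of its cluster,
and otherwise runs in $T$. It turns back only at a node of degree one
in $\Gamma_j$, and only the root can be such a node. Hence it
consists of at most three links and at most four paths of $T$. Each
of these paths is covered by two root paths of ends of chosen links.
Now (iii) follows from Lemma~\ref{lem:tree}. \qed
\end{proof}

Fix $H$, $L$, and the objects of Lemma~\ref{lem:regions}. An edge of
$H'$ has no end in $Z$ and the drawing is simple. So it has at most
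one point on each side, and there it crosses the guide of the side.

Let $R$ be a face of $\Gamma_j$. A \emph{passing arc} of $R$ is a
component of $e\cap R$, where $e$ is an edge of $H'$ with no end in
$R$. It joins two different sides of $R$ and divides $R$ into two
parts. Two vertices of $H'$ in $R$ are equivalent if no passing arc
of $R$ separates them. The equivalence classes are the \emph{classes}
of $R$, and the classes of all faces of $\Gamma_j$ are the classes of
\emph{depth} $j$. They partition $V(H')$, and there is only one class
of depth $0$.

The classes of depth $j$ refine those of depth $j-1$. Indeed, let
$R'\subseteq R$ be faces of $\Gamma_j$ and $\Gamma_{j-1}$, and let a
passing arc $\alpha$ of $R$ separate two vertices in $R'$. A curve in
$R'$ between them crosses $\alpha$ an odd number of times. So it
crosses some component of $\alpha\cap R'$ an odd number of times, and
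this component is a passing arc of $R'$ that separates them.

\begin{lemma}\label{lem:local}
Let $R$ be a face of $\Gamma_j$, and let $F$ be a set of edges of
$H'$. If every edge of $F$ intersects the boundary of $R$ or has its
ends in different classes of $R$, then $|F|=O(g|V(F)|)$.
\end{lemma}

\begin{proof}
An edge that intersects the boundary crosses one of $O(1)$ guides.
The edges that cross one guide are $(k-1)$-quasi-planar, so at most
$g|V(F)|$ of them are in $F$. It remains to count the edges of $F$
that lie inside $R$. The ends of each are separated by a passing arc.

Cut $R$ open and consider the passing arcs between two fixed sides.
Say that one arc precedes another if they are disjoint and the first
starts earlier on the first side. This is a partial order. Two
incomparable arcs belong to distinct edges that cross, so there is no
antichain of size $k$. By Dilworth's theorem, applied to every pair
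of sides, all passing arcs of $R$ are covered by $O(1)$ chains.

Let $\alpha_1,\ldots,\alpha_r$ be one of these chains. It divides $R$
into bands $B_0,\ldots,B_r$, where $\alpha_t$ lies between $B_{t-1}$
and $B_t$. Let $F'$ be the set of edges of $F$ inside $R$ whose ends
are separated by an arc of the chain. An edge $e\in F'$ visits
consecutive bands $B_{p(e)},\ldots,B_{q(e)}$ with $p(e)<q(e)$, and it
crosses $\alpha_t$ for $p(e)<t\leq q(e)$. Color the bands red or
blue, independently and uniformly, and keep $e$ if $B_{p(e)}$ is red
and $B_{q(e)}$ is blue. For some coloring, at least $|F'|/4$ edges
are kept.

Suppose that $k-1$ kept edges cross pairwise. Let $p$ be the largest
value of $p(e)$ and $q$ the smallest value of $q(e)$ among them. Two
crossing edges visit a common band, so $p\leq q$. Since $B_p$ is red
and $B_q$ is blue, we have $p<q$. Hence all $k-1$ edges cross
$\alpha_q$. With the edge that contains $\alpha_q$, we have $k$
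pairwise crossing edges, a contradiction. Thus the kept edges are
$(k-1)$-quasi-planar, and $|F'|\leq4g|V(F)|$. \qed
\end{proof}

Next we show that classes in different faces behave like vertices.

\begin{lemma}\label{lem:biclique}
Let $A_1,\ldots,A_D$ be classes of distinct faces $R_1,\ldots,R_D$ of
$\Gamma_j$. There are no $D$ vertices outside these faces such that
each of them has a neighbor in $H'$ in every $A_s$. Moreover, $G$
does not contain $K_{D,D}$.
\end{lemma}

\begin{proof}
Suppose that $v_1,\ldots,v_D$ are such vertices, and let $e_{a,s}$ be
an edge of $H'$ from $v_a$ to $A_s$. Choose a vertex $w_s\in A_s$ and
extend each $e_{a,s}$ to $w_s$ by a curve in $R_s$, in general
position. The extended edges form a drawing of $K_{D,D}$.

Let $a\neq b$ and $s\neq t$. The edge $e_{b,t}$ has no end in $R_s$,
so its part in $R_s$ consists of passing arcs. None of them separates
two vertices of $A_s$. Hence the extension of $e_{a,s}$ crosses
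$e_{b,t}$ an even number of times. The same holds with the roles
exchanged, and the two extensions lie in different faces. Therefore
the number of crossings of $e_{a,s}$ and $e_{b,t}$ has the same
parity before and after the extension.

For $a<b$ and $s<t$, color $(\{a,b\},\{s,t\})$ by two parities: that
of the number of crossings of $e_{a,s}$ and $e_{b,t}$, and that of
$e_{a,t}$ and $e_{b,s}$. By the choice of $D$, there are
$a_1<\dots<a_k$ and $s_1<\dots<s_k$ on which the color is constant.
By Proposition~\ref{prop:ht}, applied to the extended edges, one of
the two parities is odd. If it is the first, then the edges
$e_{a_x,s_x}$ for $1\leq x\leq k$ cross pairwise. If it is the
second, then the edges $e_{a_x,s_{k+1-x}}$ do. Both are impossible.

For a copy of $K_{D,D}$ in $G$, the last paragraph applies directly.
\qed
\end{proof}

Put $b=m/2^L$. A class is \emph{large} if it has more than $b$
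vertices, and \emph{small} otherwise. There are fewer than $2^L$
large classes of each depth.

\begin{lemma}\label{lem:large}
Let $F$ be a set of edges of $H'$, each of which joins a large class
of depth $j$ to another class of depth $j$. Then
$|F|=O\bigl(g\,(|V(F)|+2^{LD})\bigr)$.
\end{lemma}

\begin{proof}
Let $W=V(F)$. By Lemma~\ref{lem:local}, the number of edges of $F$
with both ends in a face $R$ of $\Gamma_j$ is $O(g|W\cap R|)$. The
sum over all faces is $O(g|W|)$.

Direct each of the other edges so that its head is in a large class.
For a face $R$, let $F_R$ be the set of these edges with head in $R$,
and let $t_R$ be the number of their distinct tails. Every edge of
$F_R$ intersects the boundary of $R$. By Lemma~\ref{lem:local},
\[
|F_R|=O\bigl(g\,(|W\cap R|+t_R)\bigr).
\]
For every face $R$ such that $v$ is the tail of an edge of $F_R$, let
$v$ select the class of the head of one such edge. The classes
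selected by $v$ are large, and they lie in distinct faces that do not
contain $v$. By Lemma~\ref{lem:biclique}, no $D$ classes are selected
by $D$ common vertices. So (\ref{eq:kst}) gives
$\sum_R t_R\leq D|W|+D\,2^{LD}$, and the claim follows. \qed
\end{proof}

Let $h(x)$ be the maximum of $|E(H)|/|V(H)|$ over all subgraphs $H$
of $G_i$ with at most $x$ vertices.

\begin{lemma}\label{lem:recursion}
There is a number $m_0$, depending only on $k$, such that every
subgraph $H$ of $G_i$ with $m\geq m_0$ vertices satisfies
\[
|E(H)|/m\;\leq\; h\bigl(m^{1-1/(5D)}\bigr)+O(g\log\log m).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:regions} with
$L=\lfloor(\log m)/(4D)\rfloor$. For large $m_0$, we have $L\geq1$
and $3\leq b\leq m^{1-1/(5D)}$. Moreover, $16^{LD}\leq m$, so that
$|Z|^D=O(m)$ and $L\,2^{LD}\leq m$.

Since $G$ does not contain $K_{D,D}$, inequality (\ref{eq:kst})
bounds the number of edges of $H$ with an end in $Z$ by
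$|Z|^2+Dm+D|Z|^D=O(m)$. It remains to count the edges of $H'$.

By Lemma~\ref{lem:regions}(ii), all classes of depth $L$ are small.
The \emph{generation} of a vertex is the least $j$ for which its
class of depth $j$ is small, and this class is its \emph{block}. As
the classes refine with the depth, all vertices of a block have the
same generation, and the blocks partition $V(H')$. A vertex is in a
large class of depth $j$ if and only if its generation exceeds $j$.
If generation $0$ occurs, then there is only one block. We
distinguish three kinds of edges.

\smallskip
(1) \emph{Both ends are in the same block.} A block has at most $b$
vertices. So there are at most $h(b)\,m$ such edges.

\smallskip
(2) \emph{The ends are in different blocks of the same generation
$j\geq1$.} Let $V_j$ be the set of vertices of generation $j$. Both
ends are in large classes of depth $j-1$. By Lemma~\ref{lem:large},
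there are $O(g(|V_j|+2^{LD}))$ such edges for which these two classes
differ. For each of the others, both ends lie in one face $R$ of
$\Gamma_{j-1}$. The edge then intersects the boundary of one of the
at most $16$ faces of $\Gamma_j$ in $R$, or it joins two different
classes of one of them. By Lemma~\ref{lem:local}, there are
$O(g|V_j\cap R|)$ such edges for each $R$. Summing over all $R$ and
$j$, we obtain $O(g(m+L\,2^{LD}))=O(gm)$ edges of this kind.

\smallskip
(3) \emph{The ends have different generations.} For $1\leq j<L$, let
$r_j$ be the largest power of two that divides $j$, and let $W_j$ be
the set of vertices with generation in the interval
$(j-r_j,\,j+r_j]$. Let $F_j$ be the set of edges within $W_j$ that
join a generation at most $j$ to a generation greater than $j$.

Every edge of this kind is in some $F_j$. Indeed, let $1\leq p<q$ be
the generations of its ends, and choose $j\in[p,q)$ with maximum
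$r_j$. The numbers $j-r_j$ and $j+r_j$ are divisible by $2r_j$, so
neither is in $[p,q)$. Thus $j-r_j<p\leq j<q\leq j+r_j$.

An edge of $F_j$ joins a small and a large class of depth $j$. By
Lemma~\ref{lem:large}, $|F_j|=O(g(|W_j|+2^{LD}))$. The sets $W_j$
with the same value of $r_j$ are disjoint, and $r_j$ takes at most
$1+\log L$ values. Hence $\sum_j|W_j|\leq m(1+\log L)$, and there are
$O(gm\log\log m)$ edges of this kind. \qed
\end{proof}

\begin{theorem}\label{thm:simple}
For every fixed $k\geq4$, a simple $k$-quasi-planar drawing with $n$
vertices has $O(n(\log\log n)^{2k-8})$ edges. In particular, this
holds for straight-line drawings without $k$ pairwise crossing edges.
\end{theorem}

\begin{proof}
For $k=4$ this is Proposition~\ref{prop:ack}. Let $k\geq5$, and let
$G$ and $g$ be as above. For fixed $i\geq2$,
Lemma~\ref{lem:recursion} gives
\[
h(x)\leq\max\bigl\{m_0,\ h(x^{1-1/(5D)})+O(g\log\log n)\bigr\}
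\qquad\text{for } x\leq n.
\]
Each application multiplies $\log x$ by $1-1/(5D)$. So $x$ drops
below $m_0$ after $O(\log\log n)$ applications, and
$h(n)=O(g(\log\log n)^2)$. The constant does not depend on $i$.

An edge of $E_0\cup E_1$ has a common end with the edge of $E_0$ or
crosses it, so there are at most $2n+gn$ such edges. Since
$\sum_i|V(G_i)|\leq2n$, the drawing $G$ has $O(gn(\log\log n)^2)$
edges. Hence
\[
g_k(n)=O\bigl(\max\{1,g_{k-1}(n)\}\cdot(\log\log n)^2\bigr),
\]
and the theorem follows by induction on $k$. \qed
\end{proof}

An edge is \emph{$x$-monotone} if every vertical line intersects it
at most once. For such edges, vertical lines can take the place of
the root paths, and two edges may cross any number of times.

\begin{theorem}\label{thm:monotone}
For every fixed $k\geq4$, a $k$-quasi-planar drawing with $n$
vertices and $x$-monotone edges has $O(n(\log\log n)^{2k-8})$ edges.
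\end{theorem}

\begin{proof}
Define $g_k$ and $g$ with respect to these drawings, and let $h$
refer to all subgraphs of $G$. After a small rotation, all vertices
and crossings have distinct $x$-coordinates. In place of
Lemma~\ref{lem:regions}, take $Z=\emptyset$, let $\Gamma_0$ be the
point at infinity, and obtain $\Gamma_j$ from $\Gamma_{j-1}$ by
adding a vertical line in each face that halves its vertices and
avoids all vertices and crossings. Put $b=\lceil m/2^L\rceil$. Every
face is a slab with at most two sides, and every passing arc joins
its two sides.

The guides are used only in the first paragraph of the proof of
Lemma~\ref{lem:local}, which we replace as follows. Let $F$ be a set
of edges that intersect a vertical line. Color their left parts and
their right parts by Proposition~\ref{prop:rw}, after shortening them
slightly at the vertices. Edges with the same pair of colors do not
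cross, so $|F|\leq3\xi^2|V(F)|$.

The rest of the proof of Lemma~\ref{lem:local} and the proofs of
Lemmas~\ref{lem:biclique}, \ref{lem:large} and~\ref{lem:recursion} do
not use simplicity. So $h(n)=O(g(\log\log n)^2)$ as before, and the
induction again starts from Proposition~\ref{prop:ack}. \qed
\end{proof}

Both theorems apply to every subgraph. Hence the vertices can be
ordered so that each has $O((\log\log n)^{2k-8})$ earlier neighbors.
The edges split into that many forests, and a greedy coloring needs
one color more than that.

\begin{corollary}\label{cor:thickness}
Let $k\geq4$ be fixed. If an $n$-vertex graph has a $k$-quasi-planar
drawing that is simple or has $x$-monotone edges, then its
arboricity, its thickness and its chromatic number are
$O((\log\log n)^{2k-8})$.
\end{corollary}

The $d$-dimensional hypercube has $\frac12 n\log n$ edges, which is
within the order of the earlier bounds. Theorem~\ref{thm:simple}
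excludes it.

\begin{corollary}\label{cor:cube}
For every $k$ and all sufficiently large $d$, every simple drawing of
the $d$-dimensional hypercube has $k$ pairwise crossing edges.
\end{corollary}

\section{Conclusion}\label{sect:concl}

For simple drawings and for drawings with $x$-monotone edges, the
number of edges of a $k$-quasi-planar graph is now known up to a
power of $\log\log n$, and so is its thickness. We close with three
questions.

(1) Is the number of edges linear? The first open case is that of
straight-line drawings with $k=5$, where our bound is
$O(n(\log\log n)^2)$.

(2) Is there a bound $O(n(\log\log n)^c)$ in which $c$ does not
depend on $k$?

(3) Does Theorem~\ref{thm:simple} hold for arbitrary drawings? There
a passing arc may return to the side from which it came. Such arcs
need not be covered by few chains, so the proof of
Lemma~\ref{lem:local} breaks down.

\begin{thebibliography}{99}

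\bibitem{a-09}
E.~Ackerman, On the maximum number of edges in topological graphs
with no four pairwise crossing edges, Discrete Comput. Geom. 41
(2009) 365--375.

\bibitem{at-07}
E.~Ackerman, G.~Tardos, On the maximum number of edges in
quasi-planar graphs, J. Combin. Theory Ser. A 114 (2007) 563--571.

\bibitem{aapps-97}
P.~K. Agarwal, B.~Aronov, J.~Pach, R.~Pollack, M.~Sharir,
Quasi-planar graphs have a linear number of edges, Combinatorica 17
(1997) 1--9.

\bibitem{b-21}
F.~J. Brandenburg, Straight-line drawings of 1-planar graphs,
arXiv:2109.01692 (2021).

\bibitem{bmp-05}
P.~Brass, W.~Moser, J.~Pach, Research Problems in Discrete Geometry,
Springer, 2005.

\bibitem{cp-92}
V.~Capoyleas, J.~Pach, A Tur\'an-type theorem on chords of a convex
polygon, J. Combin. Theory Ser. B 56 (1992) 9--15.

\bibitem{h-34}
C.~Chojnacki (H.~Hanani), \"Uber wesentlich unpl\"attbare Kurven im
dreidimensionalen Raume, Fund. Math. 23 (1934) 135--142.

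\bibitem{f-23}
H.~F\"orster, P.~Kindermann, T.~Miltzow, I.~Parada, S.~Terziadis,
B.~Vogtenhuber, Geometric thickness of multigraphs is
$\exists\mathbb{R}$-complete, arXiv:2312.05010 (2023).

\bibitem{fp-12}
J.~Fox, J.~Pach, Coloring $K_k$-free intersection graphs of geometric
objects in the plane, European J. Combin. 33 (2012) 853--866.

\bibitem{fps-13}
J.~Fox, J.~Pach, A.~Suk, The number of edges in $k$-quasi-planar
graphs, SIAM J. Discrete Math. 27 (2013) 550--561.

\bibitem{fps-24}
J.~Fox, J.~Pach, A.~Suk, Quasiplanar graphs, string graphs, and the
Erd\H{o}s--Gallai problem, European J. Combin. 119 (2024).

\bibitem{grs-90}
R.~L. Graham, B.~L. Rothschild, J.~H. Spencer, Ramsey Theory, 2nd
ed., Wiley, 1990.

\bibitem{kst-54}
T.~K\H{o}v\'ari, V.~T. S\'os, P.~Tur\'an, On a problem of
K.~Zarankiewicz, Colloq. Math. 3 (1954) 50--57.

\bibitem{kpw-15}
T.~Krawczyk, A.~Pawlik, B.~Walczak, Coloring triangle-free rectangle
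overlap graphs with $O(\log\log n)$ colors, Discrete Comput. Geom. 53
(2015) 199--220.

\bibitem{lt-79}
R.~J. Lipton, R.~E. Tarjan, A separator theorem for planar graphs,
SIAM J. Appl. Math. 36 (1979) 177--189.

\bibitem{mt-04}
A.~Marcus, G.~Tardos, Excluded permutation matrices and the
Stanley--Wilf conjecture, J. Combin. Theory Ser. A 107 (2004)
153--160.

\bibitem{pss-96}
J.~Pach, F.~Shahrokhi, M.~Szegedy, Applications of the crossing
number, Algorithmica 16 (1996) 111--117.

\bibitem{pkk-14}
A.~Pawlik, J.~Kozik, T.~Krawczyk, M.~Laso\'n, P.~Micek, W.~T.
Trotter, B.~Walczak, Triangle-free intersection graphs of line
segments with large chromatic number, J. Combin. Theory Ser. B 105
(2014) 6--10.

\bibitem{rw-19a}
A.~Rok, B.~Walczak, Outerstring graphs are $\chi$-bounded, SIAM J.
Discrete Math. 33 (2019) 2181--2199.

\bibitem{rw-19b}
A.~Rok, B.~Walczak, Coloring curves that cross a fixed curve,
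Discrete Comput. Geom. 61 (2019) 830--851.

\bibitem{sw-15}
A.~Suk, B.~Walczak, New bounds on the maximum number of edges in
$k$-quasi-planar graphs, Comput. Geom. 50 (2015) 24--33.

\bibitem{t-04}
M.~Thorup, Compact oracles for reachability and approximate distances
in planar digraphs, J. ACM 51 (2004) 993--1024.

\bibitem{t-70}
W.~T. Tutte, Toward a theory of crossing numbers, J. Combin. Theory 8
(1970) 45--53.

\bibitem{v-97}
P.~Valtr, Graph drawings with no $k$ pairwise crossing edges, in:
GD 1997, Vol. 1353 of LNCS, Springer, 1997, pp. 205--218.

\bibitem{v-98}
P.~Valtr, On geometric graphs with no $k$ pairwise parallel edges,
Discrete Comput. Geom. 19 (1998) 461--469.

\end{thebibliography}

\end{document}
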